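\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hess}{\mathcal{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Sharp multilinear Kakeya estimates for direction-separated tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
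\maketitle

\begin{abstract}
\noindent We prove the optimal $k$-linear Kakeya inequality for direction-separated tubes in $\RR^n$, with no power or logarithmic loss. Zahl obtained such an inequality at dimension $(n^2+k^2+n-k)/2n$, with a loss of $\delta^{-\eps}$. We show that it holds without loss up to and including dimension $(n^2-k)/(2n-k-1)$, and that it fails beyond this value. More generally, we find the sharp lossless inequality at every dimension $d$ with $2\le k\le d<n$; at $d=n$ a loss is necessary. The main ingredient is a Kakeya estimate for functions supported near $J$ varieties of bounded degree. Its constant is $O(J^\eps)$, however thin the neighborhoods are.
\end{abstract}

\section{Introduction}
By a $\lambda\times\delta$ tube we mean an open circular cylinder in $\RR^n$ of length $\lambda$ and radius $\delta$. We write $v(T)$ for a unit vector along the axis of $T$. A family of $1\times\delta$ tubes is direction-separated if any two of their axes make an angle of at least $\delta$. The Kakeya maximal function conjecture predicts that such a family satisfies
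\begin{equation}\label{linear}
\Big\Vert\sum_{T\in\tubes}\chi_T\Big\Vert_{\frac n{n-1}}\le C(n,\eps)\,\delta^{-\eps}\Big(\sum_{T\in\tubes}|T|\Big)^{\frac{n-1}n}.
\end{equation}
Besicovitch's construction \cite{Bes} shows that some loss in $\delta$ is needed here. The multilinear analogue behaves better. Bennett, Carbery, and Tao \cite{BCT} proved the following inequality with a loss of $\delta^{-\eps}$, and Guth \cite{G} removed the loss. See \cite{CV} for this formulation.

\begin{thm}[Multilinear Kakeya]\label{MK}
If $2\le k\le n$ and $\tubes_1,\ldots,\tubes_k$ are finite families of $1\times\delta$ tubes, then
$$
\int\Big(\sum_{T_1\in\tubes_1}\cdots\sum_{T_k\in\tubes_k}\chi_{T_1}\cdots\chi_{T_k}|v(T_1)\wedge\ldots\wedge v(T_k)|\Big)^{\frac1{k-1}}\le C(n)\,\delta^n\prod_{j=1}^k(\#\tubes_j)^{\frac1{k-1}}.
$$
\end{thm}

Zahl \cite{Z}, extending his work with Guth \cite{GZ}, showed that more is true when the tubes are direction-separated. For fixed $k$, write
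$$
\M_d=\Big(\sum_{T_1,\ldots,T_k\in\tubes}\chi_{T_1}\cdots\chi_{T_k}|v(T_1)\wedge\ldots\wedge v(T_k)|^{\frac kd}\Big)^{\frac1k}.
$$
His theorem is that
\begin{equation}\label{zahl}
\Vert\M_d\Vert_{\frac d{d-1}}\le C(n,\eps)\Big(\frac1\delta\Big)^{\frac nd-1+\eps}\Big(\sum_{T\in\tubes}|T|\Big)^{\frac{n(d-1)}{(n-1)d}}
\end{equation}
for every $\eps>0$ when $d=d_Z:=(n^2+k^2+n-k)/2n$. From this he deduced a Kakeya maximal estimate at dimension $(2-\sqrt2)n+O(1)$, which was found independently by Hickman, Rogers, and Zhang \cite{HRZ}. For $k=2$, estimates of this kind go back to Tao, Vargas, and Vega \cite{TVV}. For a recent application of \eqref{zahl} to the restriction problem, see \cite{XW}.

Our main result gives the sharp form of \eqref{zahl} at every dimension $k\le d<n$.

\begin{thm}[Sharp direction-separated multilinear Kakeya]\label{main}
Let $k$ and $n$ be integers and let $d$ be a real number, with $2\le k\le d<n$. Every direction-separated family $\tubes$ of $1\times\delta$ tubes in $\RR^n$ satisfies
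\begin{equation}\label{mainIneq}
\Vert\M_d\Vert_{\frac d{d-1}}\le C(n,d)\Big(\frac1\delta\Big)^{\frac nd-1}\Big(\sum_{T\in\tubes}|T|\Big)^{\gamma},\qquad \gamma=1-\frac{d-k}{d(n-k)}.
\end{equation}
For each $N$ between $\delta^{1-k}$ and $\delta^{1-n}$, there is a family of $\sim N$ tubes for which the two sides are comparable. The inequality is false when $k<d=n$.
\end{thm}

\begin{cor}\label{mainCor}
Let $2\le k<n$ and
$$
d_*=\frac{n^2-k}{2n-k-1}.
$$
If $k\le d\le d_*$, then \eqref{zahl} holds with $\eps=0$. If $d>d_*$, then \eqref{zahl} fails for all sufficiently small $\eps>0$.
\end{cor}

We have
$$
d_*-d_Z=\frac{(k-1)(n-k)(n-k-1)}{2n(2n-k-1)},
$$
so the dimension increases whenever $k\le n-2$. When $k=n-1$ the value $d_Z$ was already optimal, and the improvement is the removal of $\eps$. Some values are listed below.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$(n,k)$&$(4,2)$&$(4,3)$&$(5,3)$&$(7,4)$&$(10,5)$\\
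\hline
$d_Z$&$2.75$&$3.25$&$3.6$&$4.857$&$6.5$\\
$d_*$&$2.8$&$3.25$&$3.667$&$5$&$6.786$
\end{tabular}
\end{center}

The linear problem has advanced a great deal since \cite{Z}. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\RR^3$, and the preprint \cite{OAI} gives \eqref{linear} for $n=3$. A very recent preprint of Lu \cite{Lu} gives \eqref{linear} in every dimension, with a power of $\log(1/\delta)$ in place of $\delta^{-\eps}$. Combining such a bound with Theorem \ref{MK} by H\"older's inequality yields \eqref{mainIneq} with a logarithmic loss. That loss is inherited from a linear estimate in which it cannot be removed, and the main work of this paper is to show that it nevertheless disappears for every $d<n$.

We need the linear estimate as an input. To keep the argument independent of these preprints, Section \ref{linearSec} contains a short proof of it, based on Alesker's solution \cite{A} of the quaternionic Monge--Amp\`ere equation on a torus. We claim no priority for the linear estimate. The use of a periodic problem was suggested by \cite{Lu}. Quaternionic Monge--Amp\`ere potentials have also been used to prove local smoothing estimates; see the introduction of \cite{MZ}.

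\begin{rem}
The proof of Theorem \ref{main} uses only that each $\delta$-cap contains $O(1)$ directions. It therefore applies to $k$ different direction-separated families, with the largest of the quantities $\sum_{T\in\tubes_j}|T|$ on the right. We do not prove the lossless inequality with their geometric mean, and we do not determine the exact size of the loss at $d=n$.
\end{rem}

\subsection{Lines near unions of varieties}
The logarithm matters only for families that nearly attain the bound in Theorem \ref{MK}. We will see that such families cluster near a small number of $k$-dimensional varieties. What we need, then, is a Kakeya estimate whose loss depends on the number of varieties and not on $\delta$.

\begin{defn}
For $I\subset\{1,\ldots,n\}$, let $x_I$ be the projection of $x\in\RR^n$ to $\RR^I$. A \emph{sheet} of width $w$ and degree $D$ is a set
$$
\{x\in\RR^n\colon\dist(x_I,Z_I)\le w\ \text{whenever}\ \#I=k+1\},
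$$
where each $Z_I\subset\RR^I$ is the zero set of a non-zero polynomial of degree at most $D$. A function $g\colon\RR^n\to[0,1]$ is \emph{$(J,D)$-simple} if there are $J$ semi-algebraic sets of complexity at most $D$ so that $g(x)$ depends only on which of them contain $x$.
\end{defn}

A sheet should be pictured as the $w$-neighborhood of a $k$-dimensional variety. For $g\ge0$ and $v\in S^{n-1}$, let $X^*g(v)$ be the supremum of $\int_Lg$ over all lines $L$ parallel to $v$.

\begin{thm}[Kakeya estimate for unions of sheets]\label{sheetThm}
Let $2\le k<n$, $\eps>0$, $b,D\ge1$, and $0<w\le\ell$. Let $A_1,\ldots,A_J$ be semi-algebraic sets of complexity at most $D$ and diameter at most $\ell$, each contained in a sheet of width $w$ and degree $D$. If $g$ is $(J,D)$-simple and vanishes outside $\bigcup A_i$, then for all $m\ge\ell/J$,
\begin{equation}\label{sheetIneq}
m^n|\{X^*g>m\}|\le C(n,D,\eps,b)\Big(J^\eps\int g^n+J^{-b}w^{n-k}\ell^k\Big).
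\end{equation}
\end{thm}

This should be compared with the polynomial Wolff axioms. Katz and Rogers \cite{KR} proved them with a loss of $\delta^{-\eps}$, and Binyamini and Salant \cite{BS} removed that loss, with a constant that is polynomial in the complexity. A power of $J$ would be too large for our purposes. We obtain $J^\eps$ by deforming a very thin configuration into one of thickness $J^{-O(1)}$, where the linear estimate costs only a power of $\log J$.

Theorem \ref{sheetThm} is proved in Section \ref{sheetSec}. Section \ref{grainSec} describes the near-extremizers of Theorem \ref{MK}, and Section \ref{finalSec} proves Theorem \ref{main}.

\subsection{Notation}
We use $|X|$ for the natural measure of a subset of Euclidean space, a line, or a sphere, and $N_r(X)$ for the open $r$-neighborhood of $X$. An $\eta$-cube is a half-open cube of the grid $\eta\ZZ^n$. The complexity of a semi-algebraic set is the smallest total degree of a list of polynomial conditions defining it. A set is \emph{tame} if it is semi-algebraic of complexity $O(1)$, and a map is tame if its graph is. We abbreviate $(J,O(1))$-simple to $J$-simple.

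The constants implicit in $\lesssim$, $\sim$, and $O(\cdot)$ may depend on $n,d,\eps,b$, and on the complexity bounds in the hypotheses. They never depend on $\delta$ or $J$. We write $k'=k/(k-1)$.

\section{A linear estimate with logarithmic loss}\label{linearSec}
The following is a discretized dual form of \eqref{linear}.

\begin{thm}\label{linearThm}
Let $0<\delta\le1/2$. Suppose $g\ge0$ is constant on $\delta$-cubes and vanishes on those that miss $[0,1]^n$. Then $\Vert X^*g\Vert_{L^n(S^{n-1})}\lesssim(\log1/\delta)^4\Vert g\Vert_n$.
\end{thm}

\subsection{Tools from quaternionic analysis}
Regard $\HH^n$ as a right vector space over the quaternions. The quaternionic Hessian $\Hess u$ of a smooth real function $u$ is the quaternionic Hermitian matrix defined by
$$
\xi^*(\Hess u)\xi=\sum_{e\in\{1,\qi,\qj,\qk\}}\nabla^2u(\xi e,\xi e),\qquad\xi\in\HH^n.
$$
It has $n$ real eigenvalues. Their sum is $\Delta u$, and their product is the Moore determinant $\det\Hess u$. If $0<A\le A'$, then $\det A\le\det A'$. We use the following case of the quaternionic Calabi problem.

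\begin{thm}[Alesker \cite{A}]\label{alesker}
Let $F$ be a smooth positive function on the torus $\HH^n/(8\ZZ)^{4n}$, and let $\kappa^n$ be its mean value, with $\kappa>0$. There is a smooth function $u$ on the torus with $\kappa I+\Hess u>0$ and $\det(\kappa I+\Hess u)=F$.
\end{thm}

The value of $\kappa$ is forced by Stokes' theorem, which shows that $\det(\kappa I+\Hess u)$ has mean $\kappa^n$ for every periodic $u$; see \cite{AV}.

\subsection{Lines that meet many cubes}
The next proof follows Demailly's method of concentrating Monge--Amp\`ere mass at prescribed points \cite{Dem}.

\begin{lem}\label{cubesLem}
Fix $K$ of the $\delta$-cubes that meet $[0,1]^n$, and let $M\ge1$. The directions of the lines that meet at least $M$ of them form a set of measure $\lesssim(\log1/\delta)^{2n}KM^{-n}$.
\end{lem}

\begin{proof}
We may assume that $\delta$ is small and that the set of directions has normalized measure $\omega>0$. Take $\lceil1/\omega\rceil$ random rotations of the configuration. For some choice of rotations, the rotated direction sets cover a set $\Omega$ containing half of the sphere. Now dilate by $\delta$. We obtain $K'\le2K/\omega$ cubes of side $w=\delta^2$, with centers $c_s\in B(0,C\delta)$. It suffices to prove that
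\begin{equation}\label{goal2}
M\lesssim(K')^{1/n}(\log1/w)^2.
\end{equation}

\medskip\noindent{\bf Step 1: The potential.}
For $q\in\HH^n$ write $p=\operatorname{Im}q=x\qi+y\qj+z\qk$, with $x,y,z\in\RR^n$. Put $p_s=p-c_s\qi$ and $g_s(q)=-w(w^2+|p_s|^2)^{-1/2}$. We have $\sum_e|\operatorname{Im}(\xi e)|^2=3|\xi|^2$ and $\sum_e\langle p_s,\xi e\rangle^2=|p_s^*\xi|^2$. Hence $\Hess|p|^2=6I$, and
$$
\Hess g_s=\frac{3w}{(w^2+|p_s|^2)^{3/2}}\Big(I-\frac{p_sp_s^*}{w^2+|p_s|^2}\Big),\qquad
\det\Hess g_s=\frac{3^nw^{n+2}}{(w^2+|p_s|^2)^{(3n+2)/2}}.
$$
The integral of the last expression over $p\in\RR^{3n}$ is $O(w^n)$.

Let $0\le\psi(p)\le1$ be a smooth cutoff that equals $1$ for $|p|\le2$ and $0$ for $|p|\ge3$. Apply Theorem \ref{alesker} to $F=w^n+\psi\sum_s\det\Hess g_s$, and normalize the solution by $\max u=0$. Then
$$
w\le\kappa\lesssim(K')^{1/n}w.
$$
Let $\tilde u=u+\kappa|p|^2/6$ on the compact region $\{|p|\le2\}$ of the torus. There $\Hess\tilde u>0$ and $\det\Hess\tilde u>\det\Hess g_s$, so $\tilde u-g_s$ has no interior maximum. On the boundary it is at most $\kappa+w\le2\kappa$.

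Let $V(p)$ be the average of $\tilde u-2\kappa$ over $\operatorname{Re}q$. We have shown that $V\le g_s<0$ for every $s$. Also, if $v\in\RR^n$ is a unit vector, then $\zeta\mapsto V(p_0+v\zeta)$ is subharmonic on $\operatorname{Im}\HH=\RR^3$ where it is defined, because its Laplacian is $v^*(\Hess V)v$.

\medskip\noindent{\bf Step 2: An upper bound.}
Let $x=rv_0$, with $v_0\in\Omega$ and $r\in[1/4,1/2]$. Some line $L$ parallel to $v_0$ meets $M$ cubes from one rotated copy. The line $\{x+tv\}$ that joins $x$ to the point of $L$ nearest the origin makes an angle $O(\delta)$ with $L$. It therefore passes within $O(\delta^2)=O(w)$ of these cubes. Thus there are $\gtrsim M$ numbers $t_s$ that are $3w$-separated and satisfy $1/8\le|t_s|\le3/4$ and $|x+t_sv-c_s|\lesssim w$.

Let $|y|^2+|z|^2\le w^2$ and $p_0=x\qi+y\qj+z\qk$. The function $h(\zeta)=V(p_0+v\zeta)$ is negative and subharmonic on the unit ball of $\RR^3$, and $h\le-c$ on each ball $B(t_s\qi,w)$. Let $G$ be the Green function of the unit ball, normalized so that $G(0,\zeta)=|\zeta|^{-1}-1$. The sum $w\sum_sG(\zeta,t_s\qi)$ is $O(\log1/w)$ on the boundaries of the small balls, and it is $\gtrsim Mw$ at $\zeta=0$. By the maximum principle, $V(p_0)=h(0)\le-cMw/\log(1/w)$.

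Let $\bar u(y,z)$ be the average of $u$ over $\operatorname{Re}q$ and $x$. The points $x$ just considered have measure $\gtrsim1$, and $u\le0$ everywhere. Hence
\begin{equation}\label{upper}
\bar u(y,z)\le C\kappa-\frac{cMw}{\log(1/w)}\qquad\text{if }|y|^2+|z|^2\le w^2.
\end{equation}

\medskip\noindent{\bf Step 3: A lower bound.}
Let $\xi\in(\RR+\RR\qi)^n$. The function $\bar u$ is constant in the directions $\xi$ and $\xi\qi$. In the complex coordinate $y+iz$, the directions $\xi\qj$ and $\xi\qk$ are $\xi$ and $i\xi$. So the inequality $\Hess\bar u\ge-\kappa I$ implies that $\bar u+\kappa|y+iz|^2/4$ is plurisubharmonic on $\CC^n$. Its maximum $\Psi(r)$ over the ball of radius $r$ is therefore convex in $\log r$.

Since $\Delta u\ge-n\kappa$ and $\max u=0$, the sub-mean value inequality on a large ball shows that the mean of $u$ is at least $-C\kappa$. With $r_0=8\sqrt{2n}$, this gives $\Psi(r_0)\ge-C\kappa$, while $\Psi(2r_0)\le C\kappa$. By convexity, $\Psi(w)\ge-C\kappa\log(1/w)$. Comparing with \eqref{upper} gives $Mw\lesssim\kappa(\log1/w)^2$, and \eqref{goal2} follows.
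\end{proof}

\begin{proof}[Proof of Theorem \ref{linearThm}]
Summing Lemma \ref{cubesLem} over dyadic $M\lesssim1/\delta$ gives $\Vert X^*\chi_E\Vert_n\lesssim(\log1/\delta)^3|E|^{1/n}$ when $E$ is a union of cubes. In general we may assume $\max g=1$, so that $\Vert g\Vert_n\ge\delta$. The values of $g$ below $\delta$ contribute $O(\delta)$ to $X^*g$. The remaining values fall into $O(\log1/\delta)$ dyadic classes.
\end{proof}

\section{Kakeya estimates for unions of sheets}\label{sheetSec}
This section is devoted to Theorem \ref{sheetThm}. We may always assume that $J$ is larger than any given constant and that $\eps\le1/2$.

\subsection{Tools from real algebraic geometry}
We use the following facts from \cite{BCR,vdD}. A set defined from tame sets by a first-order formula of bounded length is tame. A tame set has $O(1)$ connected components. A tame map is $C^1$ outside a set of lower dimension. From a tame family of non-empty sets one can choose a point in each set by a tame map. The sets of complexity at most $D$ are the members of one semi-algebraic family, so these constructions can be carried out semi-algebraically in the parameters. Finally,
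\begin{equation}\label{loj}
\text{a positive semi-algebraic function $\rho(\eta)$ on $(0,1)$ exceeds $\eta^C$ for some $C$ and all small $\eta$.}
\end{equation}

By Wongkew's theorem \cite{Won}, the $\eta$-neighborhood of a hypersurface of bounded degree in $\RR^n$ meets a cube of side $r\ge\eta$ in a set of measure $O(\eta r^{n-1})$. In particular, if $W\subset[0,1]^n$ is tame, then the $\eta$-cubes that meet its boundary have total measure $O(\eta)$. We record one consequence. If $g$ is $J$-simple and supported in $[0,1]^n$, and $G$ is its least majorant that is constant on $\eta$-cubes, then
\begin{equation}\label{majorant}
\int G^n\le\int g^n+O(J\eta).
\end{equation}

Part (a) of the next lemma is the lossless polynomial Wolff axiom of \cite{BS}. Part (c) is a version for lines of the extension lemmas in \cite{Z,HRZ}. All three parts follow from the Jacobian argument of \cite{KR,BS}.

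\begin{lem}\label{pwa}
Let $W\subset\RR^n$ be tame and let $m>0$.
\begin{itemize}
\item[(a)] The directions of the lines that contain a segment of length $m$ in $W$ have measure $\lesssim m^{-n}|W|$.
\item[(b)] The directions of the lines that contain two such segments at distance at least $\Delta$ have measure $\lesssim m^{1-n}\Delta^{-1}|W|$.
\item[(c)] If $W\subset[0,1]^n$, then the union of the lines in {\rm(a)} meets $[0,1]^n$ in a set of measure $\lesssim m^{-n}|W|$.
\end{itemize}
\end{lem}

\begin{proof}
After splitting the sphere and permuting coordinates, we need only consider lines $L_{a,v}=\{(t,a+tv)\colon t\in\RR\}$ with $v\in[-1,1]^{n-1}$. Let $p(t)=c\prod(t-z_i)$ have degree at most $n-1$, and let $I$ be an interval. Half of $I$ has distance $\gtrsim|I|$ from every root. Therefore
\begin{equation}\label{poly}
|p(t)|\gtrsim|c|\prod_i\big(|I|+\dist(z_i,I)\big)\quad\text{on at least half of }I.
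\end{equation}

For (a) and (b), choose a suitable line $L_{a(v),v}$ in each direction, with $a$ tame. The map $(v,t)\mapsto(t,a(v)+tv)$ has Jacobian $\pm p_v(t)$, where $p_v(t)=\det(a'(v)+t)$ is monic of degree $n-1$. Where the Jacobian is non-zero, the fibers are discrete and tame, so they have $O(1)$ points. By the area formula, the integral of $|p_v(t)|$ over the preimage of $W$ is $O(|W|)$. By \eqref{poly}, each $v$ contributes $\gtrsim m^n$ in case (a). In case (b) it contributes $\gtrsim m^{n-1}\Delta$, because a given root has distance $\gtrsim\Delta$ from one of the two intervals.

For (c), fix $s\in[0,1]$. Through each point $(s,y)$ of the union choose a suitable line $(t,y+(t-s)v(y))$, with $v$ tame. The Jacobian is now a polynomial in $t$ that equals $1$ at $t=s$. By \eqref{poly}, its absolute value has integral $\gtrsim m^n$ over any interval in $[0,1]$ of length $\gtrsim m$. As before, the slice at $s$ has measure $\lesssim m^{-n}|W|$.
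\end{proof}

\subsection{Covering semi-algebraic sets by slabs}
\begin{defn}
A \emph{slab} of codimension $j$ and thickness $\rho$ is a set that, after a permutation of the coordinates, has the form
$$
P=\{x\in[0,1]^n\colon0\le x_i-\varphi_i(x_{i+1},\ldots,x_n)\le\rho\ \text{for}\ 1\le i\le j\}.
$$
The functions $\varphi_i$ are tame, but they need not be continuous. The \emph{chart} $\pi\colon P\to[0,1]^n$ replaces $x_i$ by $(x_i-\varphi_i)/\rho$ for $i\le j$. It is injective, and by Fubini's theorem it multiplies measure by $\rho^{-j}$.
\end{defn}

\begin{lem}\label{coverSheet}
The intersection of $[0,1]^n$ with a sheet of width $\delta$ is covered by $O(1)$ slabs of codimension $n-k$ and thickness $O(\delta)$. Consequently, a sheet of width $w$ meets a cube of side $\ell$ in a set of measure $\lesssim w^{n-k}\ell^k$.
\end{lem}

\begin{proof}
Let $I=\{i_1,\ldots,i_{k+1}\}$ and $Y_0=\{x\in[0,1]^I\colon\dist(x,Z_I)\le\delta\}$. By Wongkew's theorem, $Y_0$ contains no cube of side $C\delta$. So if $Y_s=\{x\colon x-[0,C\delta]e_{i_s}\subset Y_{s-1}\}$, then $Y_{k+1}$ is empty.

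If $x\in Y_{s-1}\setminus Y_s$, then $x$ lies at most $C\delta$ to the right of the left endpoint of its component in the $e_{i_s}$-fiber of $Y_{s-1}$. These endpoints are given by $O(1)$ tame functions. Thus $Y_0$ is covered by $O(1)$ sets $\{0\le x_i-\varphi(x_{I\setminus\{i\}})\le C\delta\}$ with $i\in I$. For each of these sets, discard the index $i$ and repeat the argument with $k+1$ of the remaining indices. After $n-k$ rounds we have the required slabs.
\end{proof}

A tame set of small measure need not be covered by thin slabs. The next lemma shows that the part of it which thin slabs can detect is covered in this way.

\begin{lem}\label{coverW}
Let $W\subset[0,1]^n$ be tame, with $|W|\le H\delta^j$ and $j<n$, and let $0<\tau<1$. There is a union $W'$ of $O(1)$ slabs of codimension $j$ and thickness $\rho=H\tau^{-j}\delta$ so that
$$
|(W\cap P)\setminus W'|\lesssim\tau\delta^j
$$
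for every slab $P$ of codimension $j$ and thickness $\delta$.
\end{lem}

\begin{proof}
We may fix the order of the coordinates, and we induct on $j$. For $j=0$ take $W'=[0,1]^n$. For $j\ge1$ write $x=(x_1,y)$. Let $U$ be the set of $y$ for which the fiber $W_y$ contains an interval of length $\tau\delta$, and let $V$ be the set for which it contains an interval of length $\rho$. Then $|U|\le H\tau^{-1}\delta^{j-1}$ and $|V|\le\tau\delta^{j-1}$.

Apply the induction hypothesis to $U$ to get a set $U'$, whose slabs also have thickness $\rho$. For $y\notin V$, the fiber $W_y$ is covered by $O(1)$ intervals $[\varphi_\alpha(y),\varphi_\alpha(y)+\rho]$ with $\varphi_\alpha$ tame. Let $W'$ consist of the points of $[0,1]^n$ with $y\in U'$ and $x_1$ in one of these intervals.

The slab $P$ lies over a slab $P'$ of codimension $j-1$, and its fibers have length at most $\delta$. A point of $(W\cap P)\setminus W'$ has $y\in P'\setminus U$, or $y\in V$, or $y\in(U\cap P')\setminus U'$. Each case contributes measure $O(\tau\delta^j)$.
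\end{proof}

\subsection{Deforming a thin slab}
\begin{lem}\label{slabLem}
Let $P$ be a slab of codimension $j$ and thickness $\rho$. If $g$ is $J$-simple and vanishes outside $P$, and $m\ge1/J$, then
$$
m^n|\{X^*g>m\}|\lesssim J^\eps\int g^n+J^{-b}\rho^j.
$$
\end{lem}

\begin{proof}
As before, it suffices to consider the lines $L_{a,v}$ with $v\in[-1,1]^{n-1}$, and to use the measures $dt$ and $dv$. Let $\mathcal P$ be the semi-algebraic family of all slabs that have the same codimension, order of coordinates, and complexity bound as $P$. Each slab is taken together with its chart. In the first two steps, $P\in\mathcal P$ and $\eta\in(0,1)$ are arbitrary, and all choices are made semi-algebraically in $(P,\eta)$.

\medskip\noindent{\bf Step 1: Labeling the directions.}
Let $\Omega$ be the set of $v$ for which some line $L_{a,v}$ lies in $P$ for all $t$ in an interval of length $\eta$. Choose such a line $L_{a(v),v}$ and such an interval $I(v)$, and put $p_v(t)=\det(a'(v)+t)$. Let $U$ be the set of $(v,t)$ for which $a$ is $C^1$ near $v$, $t\in I(v)$, and $|p_v(t)|\ge c\eta^{n-1}$. By \eqref{poly}, almost every $v\in\Omega$ has a fiber in $U$ of length between $\eta/2$ and $\eta$.

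Under the map $(v,t)\mapsto\pi(t,a(v)+tv)$, each $\xi\in[0,1]^n$ has $O(1)$ preimages in $U$. List them in lexicographic order as $(v_\alpha(\xi),t_\alpha(\xi))$, and put $\omega_\alpha(\xi)=(\eta|p_{v_\alpha}(t_\alpha)|)^{-1}$. If there are fewer than $\alpha$ preimages, put $\omega_\alpha(\xi)=0$. Then $\omega_\alpha\lesssim\eta^{-n}$. By a change of variables, every $\Phi\ge0$ satisfies
\begin{equation}\label{labels}
\int_\Omega\Phi(v)\,dv\sim\rho^j\int_{[0,1]^n}\sum_\alpha\Phi(v_\alpha(\xi))\,\omega_\alpha(\xi)\,d\xi.
\end{equation}

\medskip\noindent{\bf Step 2: Finding a thick slab with the same lines.}
The \emph{trace} of $L_{a,v}$ in $P$ is the set $\{(t,\pi(x))\colon x=(t,a+tv)\in P\}\subset[0,1]^{n+1}$. Put $\sigma=\eta^{2n+1}$. Let $\tilde P\in\mathcal P$ be a second slab, and mark the objects attached to it with a tilde. Say that $\tilde P$ \emph{matches $P$ at $\xi$} if the following hold for each $\alpha$ with $\omega_\alpha(\xi)>\sigma$.
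\begin{itemize}
\item $\tilde\omega_\alpha(\xi)\ge\omega_\alpha(\xi)-\sigma$.
\item The trace in $P$ of each line with direction $v_\alpha(\xi)$ lies in the $\sigma$-neighborhood of the trace in $\tilde P$ of some line with direction $\tilde v_\alpha(\xi)$.
\end{itemize}
Write $P\prec\tilde P$ if the set of $\xi$ at which matching fails contains no cube of side $\sigma$. This is a semi-algebraic condition on $(P,\tilde P,\eta)$. The exceptional set is tame, so when $P\prec\tilde P$ it has measure $O(\sigma)$ by Wongkew's theorem.

We claim that for fixed $\eta$ there are finitely many slabs so that every $P\in\mathcal P$ satisfies $P\prec\tilde P$ for one of them. To each trace, attach the set of $\frac\sigma{n+1}$-cubes that it meets. Define the \emph{type} of $\xi$ to consist of the following data for each $\alpha$: the integer $\lfloor\omega_\alpha(\xi)/\sigma\rfloor$, and the collection of sets of cubes attached to lines with direction $v_\alpha(\xi)$. There are finitely many types. If $\xi$ has the same type for $P$ and for $\tilde P$, then $\tilde P$ matches $P$ at $\xi$.

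The set of $\xi$ of a given type is semi-algebraic, with complexity bounded in terms of $\eta$. By Wongkew's theorem, such sets can be uniformly approximated in measure by unions of cubes from a fine grid. Hence we can divide $\mathcal P$ into finitely many classes, so that two slabs in the same class give the same type to every $\xi$ outside a set of measure less than $\sigma^n$. Choosing one slab from each class proves the claim.

Let $\rho_*(\eta)$ be the supremum of the $r\le1$ for which every $P\in\mathcal P$ satisfies $P\prec\tilde P$ for some $\tilde P$ of thickness at least $r$. This function is semi-algebraic, and it is positive by the claim. By \eqref{loj}, there is a constant $C_0$ with the following property. If $\eta$ is small, then every $P\in\mathcal P$ satisfies $P\prec\tilde P$ for some $\tilde P$ with $\tilde\rho\ge\eta^{C_0}$.

\medskip\noindent{\bf Step 3: Transferring the estimate.}
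Return to the given $P$ and $g$. Put $\eta=J^{-b-2}$, and choose $\tilde P$ as above. Extend $g\circ\pi^{-1}$ by zero, and let $G$ be its least majorant that is constant on $\eta$-cubes. By \eqref{majorant},
\begin{equation}\label{Gbound}
\int G^n\le\rho^{-j}\int g^n+O(J\eta).
\end{equation}
Let $G^+$ be obtained by taking the maximum of $G$ over each cube and its neighbors. Then $\int(G^+)^n\lesssim\int G^n$. Define
$$
h=(G\circ\pi)\chi_P,\qquad\tilde h=(G^+\circ\tilde\pi)\chi_{\tilde P}.
$$

Suppose the trace of $L$ in $P$ lies in the $\sigma$-neighborhood of the trace of $\tilde L$ in $\tilde P$, and let $\lambda>0$. The set of times at which $h>\lambda$ on $L$ lies in the $\sigma$-neighborhood of the set of times at which $\tilde h>\lambda$ on $\tilde L$. The latter set is a union of $O(\eta^{-n})$ intervals. Integrating in $\lambda$, we get $\int_Lh\le\int_{\tilde L}\tilde h+O(\sigma\eta^{-n})$.

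We now apply \eqref{labels} to both slabs. We use that $X^*h$ and $X^*\tilde h$ are at most $1$, that $\omega_\alpha,\tilde\omega_\alpha\lesssim\eta^{-n}$, and that matching fails on a set of measure $O(\sigma)$. Since $\sigma\eta^{-2n}=\eta$, the result is
\begin{equation}\label{transfer}
\rho^{-j}\int_\Omega(X^*h)^n\lesssim\tilde\rho^{-j}\int(X^*\tilde h)^n+\eta.
\end{equation}
The function $\tilde h$ is $O(\eta^{-n})$-simple, and $\int\tilde h^n\lesssim\tilde\rho^j\int G^n$. Apply \eqref{majorant} and Theorem \ref{linearThm} to it at the scale $\eta^{C_0j+n+1}$. This gives
\begin{equation}\label{thick}
\int(X^*\tilde h)^n\lesssim(\log1/\eta)^{4n}\tilde\rho^j\Big(\int G^n+\eta\Big).
\end{equation}

Finally, $g\le h$. A line with $\int_Lg>m$ contains a segment of length $\gtrsim1/J$ in $P$, so its direction belongs to $\Omega$. The lemma now follows from \eqref{Gbound}, \eqref{transfer}, and \eqref{thick}.
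\end{proof}

\subsection{Lines inside many sheets}
We pass from one slab to many sheets by a ball-growing argument. Call a line \emph{rich} in $W$ if it contains a segment of length $J^{-3}$ in $W$. If $W$ is tame and $L$ is not rich in $W$, then $|L\cap W|\lesssim J^{-3}$.

\begin{lem}\label{unitCube}
Theorem \ref{sheetThm} holds when $\ell=\sqrt n$ and all the sets $A_i$ lie in $[0,1]^n$.
\end{lem}

\begin{proof}
Put $j=n-k$. We may assume $m\le\sqrt n$. For $W\subset[0,1]^n$, let $W^+$ be the union of $W$ and the lines that are rich in $W$, intersected with $[0,1]^n$. If $W$ is tame then so is $W^+$, and $|W^+|\lesssim J^{3n}|W|$ by Lemma \ref{pwa}(c).

Let $g_1=g$, and suppose $g_i$ has been defined. Put $W_0=A_i$ and $W_{r+1}=W_r^+$. By Lemma \ref{coverSheet}, the numbers
$$
\Phi_r=\int_{W_r}g_i^n+J^{-b-2}w^j
$$
lie between $J^{-b-2}w^j$ and $CJw^j$. Hence $\Phi_{r+1}\le J^\eps\Phi_r$ for some $r\le(b+4)/\eps$. For this $r$, define
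$$
V_i=W_r,\qquad g_{i+1}=g_i(1-\chi_{V_i}),\qquad h_i=g_i\chi_{V_i^+}.
$$
The sets $V_i$ and $V_i^+$ are built from $A_i$ in $O(1)$ steps. So they are tame, they have measure at most $J^{O(1)}w^j$, and $h_i$ is $O(J)$-simple. The functions $g_i\chi_{V_i}$ have disjoint supports and sum to $g$. Therefore
\begin{equation}\label{sumh}
\sum_{i=1}^J\int h_i^n\le J^\eps\Big(\int g^n+J^{-b-1}w^j\Big).
\end{equation}

Suppose $\int_Lg>m$. Then $L$ is rich in some $V_i$, since otherwise $\int_Lg\lesssim J^{-2}$. Take the first such $i$. The earlier sets contribute $O(J^{-2})$ to the integral, and $L\cap[0,1]^n\subset V_i^+$. Thus $\int_Lh_i>m/2$. By \eqref{sumh}, it now suffices to prove for each $i$ that
\begin{equation}\label{oneCluster}
m^n|\{X^*h_i>m/2\}|\lesssim J^\eps\int h_i^n+J^{-b-1}w^j,
\end{equation}
and then to rename $2\eps$ as $\eps$.

Apply Lemmas \ref{coverSheet} and \ref{coverW} to $W=V_i^+$, with $\tau=J^{-b-3n-2}$. We obtain a union $W'$ of $O(1)$ slabs of thickness $J^{O(1)}w$, so that each of the $J$ tame sets $(W\cap A_l)\setminus W'$ has measure $\lesssim\tau w^j$. By Lemma \ref{pwa}(a), the lines that are rich in one of these sets have directions of total measure $\lesssim J^{-b-1}w^j$.

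Any other line with $\int_Lh_i>m/2$ has $\int_Lh_i\chi_P\gtrsim m$ for one of the slabs $P$ that form $W'$. Applying Lemma \ref{slabLem} to these slabs, with a larger value of $b$, gives \eqref{oneCluster}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheetThm}]
After a dilation we have $\ell=1$. Since $X^*g\le J$, we may assume $m\le J$. Put $\Delta=J^{b+4n}$. By Lemma \ref{pwa}(b), the lines that are rich in two sets $A_i,A_{i'}$ at distance at least $\Delta$ have directions of measure $\lesssim J^{3n-1}\Delta^{-1}w^{n-k}$. This is acceptable even after multiplication by $m^n$.

Join $A_i$ to $A_{i'}$ if their distance is less than $\Delta$, and consider the connected components of the resulting graph. Their unions are disjoint and have diameter at most $2J\Delta$. Each remaining line with $\int_Lg>m$ collects more than $m/2$ from a single component. Rescale each component into $[0,1]^n$, and apply Lemma \ref{unitCube} with a sufficiently large power of $J$ in place of $J$, a smaller $\eps$, and a larger $b$. Summing over the components gives \eqref{sheetIneq}.
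\end{proof}

\section{A grains decomposition for near-extremizers}\label{grainSec}
From now on $2\le k<n$, and we dilate by $R=1/\delta$. Thus $\tubes$ consists of $N\lesssim R^{n-1}$ tubes of length $R$ and radius $1$, whose directions are $1/R$-separated. Write $\tubes(F)$ for the set of tubes that meet $F$, and define
$$
\nu(F)=\int_F\M_k^{k'}.
$$
Theorem \ref{MK}, applied to $\tubes(F)$, says that
\begin{equation}\label{localMK}
\nu(F)\lesssim(\#\tubes(F))^{k'}.
\end{equation}

We first show that a set on which \eqref{localMK} is nearly sharp has a large part in a single sheet. We use the polynomial partitioning theorem of Guth and Katz \cite{GK} in the form \cite[Theorem 1.4]{G2}. It says that for every non-negative $L^1$ function on $\RR^{k+1}$ and every $D\ge1$, there is a non-zero polynomial of degree at most $D$ whose zero set has as its complement a disjoint union of $\sim D^{k+1}$ open cells, each carrying the same integral. The division into a cellular case and an algebraic case is as in \cite{G2,GZ,Z}.

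\begin{lem}\label{inverse}
There are constants $D$ and $C_0$, depending only on $n$, so that every measurable set $F$ satisfies
$$
\nu(F)^{1+\beta}\le C_0(\#\tubes(F))^{k'}\sup_S\nu(F\cap S)^{\beta},\qquad\beta=1/k^2.
$$
Here $S$ ranges over sheets of width $1$ and degree $D$.
\end{lem}

\begin{proof}
We induct on $\#\tubes(F)$, and we may assume $\nu(F)>0$. In this proof the implicit constants do not depend on $D$. Start with $F'=F$, and run through the sets $I$ with $\#I=k+1$. At each stage, partition the push-forward of $\nu|_{F'}$ to $\RR^I$ by a hypersurface $Z_I$ of degree at most $D$. If at least half of $\nu(F')$ comes from points with $\dist(x_I,Z_I)\le1$, replace $F'$ by the set of these points and continue.

\medskip\noindent{\bf Algebraic case.}
If we pass through every $I$, then some sheet has $\nu(F\cap S)\gtrsim\nu(F)$. The lemma follows from \eqref{localMK} if $C_0$ is large.

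\medskip\noindent{\bf Cellular case.}
Otherwise, at some stage the sets $F_O=\{x\in F'\colon x_I\in O,\ \dist(x_I,Z_I)>1\}$ carry half of $\nu(F')$, where $O$ ranges over the cells. Thus $\gtrsim D^{k+1}$ of them have $\nu(F_O)\gtrsim D^{-k-1}\nu(F)$.

If $T$ meets $F_O$, then the projection of its axis meets $O$. That projection meets at most $D+1$ cells. So one of the cells just selected has $\#\tubes(F_O)\lesssim D^{-k}\#\tubes(F)$. If $D$ is large, the induction hypothesis applies to $F_O$ and gives
$$
\nu(F)^{1+\beta}\lesssim D^{(k+1)(1+\beta)-kk'}C_0(\#\tubes(F))^{k'}\sup_S\nu(F\cap S)^\beta.
$$
The exponent of $D$ is $-1/(k^2(k-1))$, so the induction closes when $D$ is large.
\end{proof}

Fix this value of $D$. An \emph{$\ell$-patch} is the intersection of a sheet of width $1$ and degree $D$ with an axis-parallel cube of side $\ell$. The next lemma uses direction separation to localize to a patch.

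\begin{lem}\label{localize}
Let $C_1=3k(k^2+1)$, and let $J$ be sufficiently large. Suppose that $\nu(F)\ge J^{-2}N^{k'}$, and that $\ell\ge1$ is a power of two with $R^{n-1}\ell^{k-n}\le J^{-2C_1}N$. Then some $\ell$-patch $A$ has $\nu(F\cap A)\ge J^{-C_1}N^{k'}$.
\end{lem}

\begin{proof}
By Lemma \ref{inverse}, we may replace $F$ by a subset that lies in one sheet $S$ and satisfies
\begin{equation}\label{massInSheet}
\nu(F)\gtrsim J^{-2(k^2+1)}N^{k'}.
\end{equation}
After a translation, all the tubes lie in one large dyadic cube. Put $\kappa=J^{-C_1}$, and call a dyadic cube $Q$ \emph{heavy} if $\nu(F\cap Q)\ge\kappa N^{k'}$. The large cube is heavy, and by \eqref{localMK} there are $O(1/\kappa)$ heavy cubes of each size. Suppose for contradiction that no cube of side $\ell$ is heavy. Let $\mathcal Q$ be the set of maximal non-heavy dyadic subcubes of the large cube. They partition it, and each has side at least $\ell$.

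Call $T$ \emph{bad} if, for some $\ell'\ge\ell$ and some heavy cube $Q$ of side $2\ell'$, the axis of $T$ contains a segment of length $\ell'$ in $N_1(S)\cap3Q$. In that case, every direction within $c/R$ of $v(T)$ is the direction of a segment of length $\ell'$ in $N_2(S)\cap5Q$. This set has measure $\lesssim(\ell')^k$. By Lemma \ref{pwa}(a), the number of bad tubes is
$$
\lesssim\sum_{\ell'\ge\ell}\kappa^{-1}R^{n-1}(\ell')^{k-n}\lesssim\kappa N,
$$
where the sum is dyadic. By Theorem \ref{MK}, the $k$-tuples that contain a bad tube contribute $O(\kappa^{1/(k-1)}N^{k'})$ to $\nu(F)$.

Now let $T$ be a tube that is not bad. Its axis meets $N_1(S)$ in $O(1)$ segments. If $T$ meets $F\cap Q$ for some $Q\in\mathcal Q$, then one of these segments passes within distance $1$ of $Q$. Since the parent of $Q$ is heavy, this segment is no longer than the side of $Q$. A segment can be related in this way to only $O(1)$ disjoint cubes. So if $N_Q$ is the number of tubes that meet $F\cap Q$ and are not bad, then $\sum_QN_Q\lesssim N$.

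The tuples with no bad tube therefore contribute
$$
\lesssim\sum_{Q\in\mathcal Q}\min(\kappa N^{k'},N_Q^{k'})\le(\kappa N^{k'})^{1/k}\sum_{Q\in\mathcal Q}N_Q\lesssim\kappa^{1/k}N^{k'}.
$$
Altogether $\nu(F)\lesssim J^{-3(k^2+1)}N^{k'}$, which contradicts \eqref{massInSheet}.
\end{proof}

We will apply these lemmas to the level sets of a single function. Define
$$
\mu=\sum_{T\in\tubes}\chi_T,\qquad f=\M_k^k/\mu^{k-1},\qquad\I(F)=\int_F\mu,
$$
with $f=0$ where $\mu=0$. Fix $\phi>0$, let $E=\{\phi\le f<2\phi\}$, and suppose that $\I(E)>0$. Put
\begin{equation}\label{params}
M=\frac{\I(E)}N,\qquad\Lambda=\frac N{\phi M^{k-1}},\qquad J=\frac{NM^{n-k}}{R^{n-1}}.
\end{equation}
Thus $M\lesssim R$ is comparable to the average length that a tube spends in $E$. Since $\M_k^{k'}=f^{1/(k-1)}\mu$, we have
\begin{equation}\label{nuI}
\nu(F)\sim\phi^{\frac1{k-1}}\I(F)\quad\text{for }F\subset E,\qquad\nu(E)\sim\Lambda^{-\frac1{k-1}}N^{k'}.
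\end{equation}
In particular $\Lambda\gtrsim1$, and $\Lambda$ measures the slack in \eqref{localMK}. The number $J$ compares $N$ with the number of directions that one $M$-patch can accommodate.

The main result of this section replaces $\chi_E$ by a function to which Theorem \ref{sheetThm} applies.

\begin{prop}\label{grains}
Suppose that $J$ is sufficiently large and $\Lambda\le J$. Then there are a $J^{O(1)}$-simple function $g$ and numbers $X_T\ge0$, for $T\in\tubes$, with the following properties.
\begin{itemize}
\item[\rm G1.] $g$ vanishes outside a union of $J^{O(1)}$ tame sets. Each has diameter at most $J^{O(1)}M$ and lies in a sheet of width $6$.
\item[\rm G2.] $\int g^n\lesssim\Lambda M^k$.
\item[\rm G3.] $\sum_TX_T\gtrsim MN$.
\item[\rm G4.] $X^*g(v)\gtrsim X_T$ whenever $v$ is within $c/R$ of $v(T)$.
\end{itemize}
\end{prop}

\begin{proof}
Since $N\lesssim R^{n-1}$ and $J$ is large, we have $M\ge1$. Let $\ell$ be the least power of two exceeding $J^{2C_1}M$. By \eqref{nuI}, Lemma \ref{localize} applies to every $F\subset E$ with $\I(F)\ge\I(E)/2$. It gives an $\ell$-patch $A$ with $\I(F\cap A)\gtrsim J^{-C_1}\I(E)$.

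\medskip\noindent{\bf Step 1: Separated patches.}
Let $F_1=E$. As long as $\I(F_i)\ge\I(E)/2$, choose an $\ell$-patch $A_i$ that maximizes $\I(F_i\cap A_i)$ up to a factor of two, and put
$$
E_i=F_i\cap A_i,\qquad F_{i+1}=F_i\setminus N_{10}(A_i).
$$
The process stops after $J_1\lesssim J^{C_1}$ steps. By translating the hypersurfaces $Z_I$ and the cube, we can cover $N_{10}(A_i)$ by $O(1)$ patches. So the choice of $A_i$ gives $\I(F_i\setminus F_{i+1})\lesssim\I(E_i)$, and hence $\sum_i\I(E_i)\gtrsim MN$. The sets
$$
W_i=N_5(A_i)\setminus\bigcup_{i'<i}N_5(A_{i'})
$$
are disjoint, and $N_5(E_i)\subset W_i$.

\medskip\noindent{\bf Step 2: Grains.}
Let $\ell_1=\max(1,M/(JJ_1^2))$. A \emph{grain} is a non-empty set $G=E_i\cap Q$, where $Q$ is an $\ell_1$-cube. Put $G^*=W_i\cap9Q$. There are $J^{O(1)}$ grains, and the sets $G^*$ have bounded overlap. Moreover,
\begin{equation}\label{grainSize}
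|G^*|\lesssim\ell_1^k,\qquad\I(G)\lesssim\ell_1\,\#\tubes(G),
\end{equation}
where the first bound comes from Lemma \ref{coverSheet}.

Say that $T$ \emph{crosses} $G$ if its coaxial line contains a segment of length $\ell_1$ that passes within distance $1$ of $T\cap G$ and whose $2$-neighborhood lies in $W_i$. That neighborhood then lies in $G^*$. If $\ell_1=1$, every tube that meets $G$ crosses it.

In general, consider the points $y$ on the coaxial line of $T$ with $B(y,2)\subset W_i$. They form $O(J_1)$ intervals, and these intervals contain the orthogonal projection of $T\cap E_i$. If $T$ meets $G=E_i\cap Q$ without crossing it, then $Q$ is within distance $1$ of one of these intervals, and that interval has length at most $\ell_1$. Summing over $i$, each tube meets $O(J_1^2)$ grains that it does not cross.

Call $G$ \emph{good} if at least half of the tubes in $\tubes(G)$ cross it. If $\ell_1=1$, every grain is good. Otherwise, \eqref{grainSize} shows that the grains that are not good have total $\I$-measure $\lesssim\ell_1J_1^2N=MN/J$. In both cases,
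\begin{equation}\label{goodMass}
\sum_{G\text{ good}}\I(G)\gtrsim MN.
\end{equation}

\medskip\noindent{\bf Step 3: The function $g$.}
For a good grain, define
$$
w_G=\frac{c\,\I(G)}{\ell_1\,\#\tubes(G)},
$$
with $c$ so small that $w_G\le1$. Let $g=\max_Gw_G\chi_{G^*}$, and let $X_T$ be the sum of $w_G\ell_1$ over the good grains that $T$ crosses. The function $g$ is determined by membership in the sets $N_5(A_i)$ and the cubes $9Q$. So it is $J^{O(1)}$-simple, and G1 holds. Property G3 follows from \eqref{goodMass}.

The segments in the definition of crossing lie within $O(R)$ of the center of $T$. Hence a line through the center of $T$, with direction within $c/R$ of $v(T)$, meets $G^*$ in length at least $\ell_1$ for every grain that $T$ crosses. Since the sets $G^*$ have bounded overlap, this gives G4.

Finally, \eqref{localMK} and \eqref{nuI} give $\phi\,\I(G)^{k-1}\lesssim(\#\tubes(G))^k$. Using \eqref{grainSize},
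$$
\int g^n\le\int g^k\lesssim\sum_G\frac{\I(G)^k}{(\#\tubes(G))^k}\lesssim\frac1\phi\sum_G\I(G)\le\frac{MN}\phi=\Lambda M^k.\qedhere
$$
\end{proof}

\section{Sharp $k$-linear estimates for direction-separated tubes}\label{finalSec}
We keep the notation of Section \ref{grainSec}. The linear estimate alone would bound $J/\Lambda$ by a power of $\log R$. The next proposition replaces this loss by one that depends only on $\Lambda$.

\begin{prop}\label{key}
For every $\eps>0$, the quantities in \eqref{params} satisfy $J\lesssim\Lambda^{1+\eps}$.
\end{prop}

\begin{proof}
Since $\Lambda\gtrsim1$, we may assume that $J$ is large and $\Lambda\le J$. Let $g$ and $X_T$ be given by Proposition \ref{grains}. Apply Theorem \ref{sheetThm} with $w=6$, with $\ell=J^{O(1)}M$, and with a large power of $J$ in place of $J$. We choose this power so that the theorem applies to all $m\gtrsim M$ and the last term in \eqref{sheetIneq} is at most $M^k$. By G2, G4, and direction separation, for every $\eps'>0$ and all $m\ge cM$ we have
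$$
\#\{T\colon X_T>m\}\lesssim_{\eps'}R^{n-1}m^{-n}J^{\eps'}\Lambda M^k.
$$
If $c$ is small, then by G3 the tubes with $X_T>cM$ contribute $\gtrsim MN$ to $\sum X_T$. Summing over dyadic $m\ge cM$, we get
$$
MN\lesssim_{\eps'}R^{n-1}M^{1-n}J^{\eps'}\Lambda M^k.
$$
This says that $J^{1-\eps'}\lesssim_{\eps'}\Lambda$.
\end{proof}

\begin{proof}[Proof of \eqref{mainIneq}]
The case $d=k$ is Theorem \ref{MK}, so let $k<d<n$. H\"older's inequality for the sum over $k$-tuples gives $\M_d\le\M_k^{k/d}\mu^{1-k/d}$. Equivalently,
\begin{equation}\label{pointwise}
\M_d^{\frac d{d-1}}\le f^{\frac1{d-1}}\mu.
\end{equation}
Put
$$
M_*=(R^{n-1}/N)^{\frac1{n-k}},\qquad\phi_*=N/M_*^{k-1}.
$$
For $j\in\ZZ$, take $\phi=2^j\phi_*$ and write the corresponding value of $M$ as $a_jM_*$. When $a_j>0$, the parameters in \eqref{params} are $J=a_j^{n-k}$ and $\Lambda=2^{-j}a_j^{1-k}$. The bound $\Lambda\gtrsim1$ and Proposition \ref{key} therefore give
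$$
a_j\lesssim2^{-\frac j{k-1}}\qquad\text{and}\qquad a_j\lesssim2^{-\theta j},\quad\text{where }\theta=\frac{1+\eps}{n-1+\eps(k-1)}.
$$
Since $k<d<n$, we can fix $\eps>0$ so that $\theta<\frac1{d-1}<\frac1{k-1}$. Using the first bound for $j\ge0$ and the second for $j<0$, we find that $\sum_j2^{j/(d-1)}a_j\lesssim1$. By \eqref{pointwise},
$$
\int\M_d^{\frac d{d-1}}\lesssim\phi_*^{\frac1{d-1}}M_*N\sum_j2^{\frac j{d-1}}a_j\lesssim N^{\frac d{d-1}}M_*^{\frac{d-k}{d-1}}.
$$
Undoing the dilation multiplies the $L^{d/(d-1)}$ norm by $\delta^{n(d-1)/d}$. For the original tubes, $N\sim\delta^{1-n}\sum|T|$ and $M_*\sim(\sum|T|)^{-1/(n-k)}$. Substituting these values gives \eqref{mainIneq}.
\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorem \ref{main}]
We return to $1\times\delta$ tubes. Write $x=(x',x'')\in\RR^k\times\RR^{n-k}$, and let $C\delta\le r\le c$. For $1\le j\le k$, take tubes centered at $-re_j$ whose directions form a maximal $\delta$-separated subset of
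$$
\{v\in S^{n-1}\colon|v-e_j|\le c_0,\ |v''|\le\delta/r\}.
$$
Here $c_0$ is small, so any $k$ tubes from different groups have $|v(T_1)\wedge\ldots\wedge v(T_k)|\gtrsim1$.

There are $\sim\delta^{1-k}r^{k-n}$ tubes in all, so $\sum|T|\sim(\delta/r)^{n-k}$. As $r$ varies, the number of tubes ranges from $\sim\delta^{1-k}$ to $\sim\delta^{1-n}$. Each point with $|x'|\le c_1r$ and $|x''|\le c_1\delta$ lies in $\gtrsim r^{1-n}$ tubes from each group. Therefore, for every $d\ge k$,
\begin{equation}\label{example}
\Vert\M_d\Vert_{\frac d{d-1}}\gtrsim r^{1-n}(r^k\delta^{n-k})^{\frac{d-1}d}\sim\delta^{1-\frac nd}\Big(\sum|T|\Big)^\gamma.
\end{equation}

Now let $k<d=n$. By \cite{Bes}, there is a family of $\sim1/\delta$ planar segments $\{(t,a+tv)\colon0\le t\le1\}$, with $\delta$-separated slopes $v\in[0,c]$, whose $\delta$-neighborhoods have a union of area $o(1)$ as $\delta\to0$. Let $\mu_0$ be the sum of the indicator functions of these neighborhoods.

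Let $u_1,\ldots,u_k\in\RR^{n-2}$ be the origin and $k-1$ standard basis vectors. For each $j$, each planar segment, and each $u\in\delta\ZZ^{n-2}$ with $|u|\le c$, take a tube around
$$
\{(t,\ tu_j+(t+1)u,\ a+tv)\colon0\le t\le1\}.
$$
After adjusting the lengths and radii by constant factors, we have a direction-separated family with $\sum|T|\sim1$. Tubes with different $j$ are uniformly transverse. If $0<t\le c/4$ and $|y|\le c/4$, then the point $(t,y,s)$ lies in $\gtrsim\mu_0(t,s)$ tubes for each $j$. Hence
$$
\int\M_n^{\frac n{n-1}}\gtrsim\int_{0<t\le c/4}\mu_0^{\frac n{n-1}}.
$$
On this range $\mu_0$ has integral $\sim1$ and support of area $o(1)$. By H\"older's inequality, the right side tends to infinity. So \eqref{mainIneq} fails at $d=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
We have $d_*<n$, and
$$
\gamma\ge\frac{n(d-1)}{(n-1)d}\iff\frac{d-k}{n-k}\le\frac{n-d}{n-1}\iff d\le d_*.
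$$
Since $\sum|T|\lesssim1$, the first assertion follows from \eqref{mainIneq}. If $d>d_*$, then \eqref{example} with $r\sim1$ violates \eqref{zahl} by a power of $\delta$.
\end{proof}

\end{document}
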